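\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\def\R{\mathbb{R}}
\def\bC{\mathbf{C}}
\def\calH{\mathcal{H}}
\def\calA{\mathcal{A}}
\def\calE{\mathcal{E}}
\def\calL{\mathcal{L}}
\def\e{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Self-similarity and nonuniqueness]{Forward self-similarity and non-uniqueness\\ for mean curvature flow from conical singularities\\ in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

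\begin{abstract}
We study mean curvature flow, in any dimension and codimension, from a submanifold $M$ with an isolated conical singularity.
We assume that $M$ approaches its cone at a logarithmic rate.
This is automatic if $M$ is minimal, or if $M$ is the singular time slice of a smooth flow with an asymptotically conical tangent flow.
We prove that every forward blow-up of every unit-regular Brakke flow from $M$ is self-expanding, and that there is a flow whose forward blow-ups minimize the expander functional.
Consequently, a flow can leave a minimal $M$ at the parabolic rate if and only if the cone is not area-minimizing mod $2$, and in that case uniqueness fails.
An example shows that forward blow-ups need not be self-similar at a nonisolated singularity.
The flows are constructed by pasting a profile into a region of size $\sqrt t$ around the singular point.
An almost monotone relative entropy takes the place of the comparison principle.
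\end{abstract}

\maketitle

\section{Introduction and main results}
The subject of this paper is the initial value problem for mean curvature flow
\begin{equation}\label{MCF}
\begin{cases}
(\partial_tx)^\perp=H, & x\in M_t,\ t>0,\\
M_0=M,
\end{cases}
\end{equation}
where $2\le n<N$ and $M\subset\R^N$ is an $n$-dimensional submanifold with a singular point at the origin.
Parabolic blow-ups of a flow are always self-similar before the time of a singularity.
We ask whether they are also self-similar after it.
We also ask when a singular minimal submanifold, which is a stationary solution of problem~\eqref{MCF}, admits a second solution that moves.

We first fix some notation.
The mean curvature vector is $H$, the second fundamental form is $A$, and $x^\perp$ is the normal part of $x$.
We write $B(x,r)$ for an open ball and $B_r:=B(0,r)$.
A rectifiable set is identified with its area measure and with the mod $2$ chain that it defines.
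An integral varifold is identified with its weight measure, and its mod $2$ chain is the set where the multiplicity is odd.
A \emph{regular cone} is the cone $\bC$ over a smooth closed embedded $(n-1)$-dimensional submanifold $L$ of the unit sphere, not necessarily connected.
Our assumptions on $M$ are the following:
\begin{itemize}
\item[(A1)] $M$ is compact, $\calH^n(M)<\infty$, and outside a closed $\calH^n$-null set $M$ is a smooth embedded submanifold with compact, possibly empty, boundary $\Gamma\not\ni0$. The mod $2$ boundary of $M$ is $\Gamma$;
\item[(A2)] As $\lambda\to\infty$, $\lambda M$ converges to a regular cone $\bC$, smoothly and with multiplicity one on compact subsets of $\R^N\setminus\{0\}$;
\item[(A3)] There is $\beta\in(0,1]$ such that
\[
\int_{M\cap B_r}\frac{|x^\perp|}{|x|^{n+1}}\di\calH^n\le C|\log r|^{-\beta}\quad\text{for small}\ r>0.
\]
\end{itemize}

We work with integral Brakke flows \cite{B78,I94}.
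Such a flow is \emph{unit-regular} if it is smooth in a space-time neighborhood of each point of Gaussian density one.
This prevents a smooth sheet from vanishing suddenly.

\begin{definition}\label{D1}
Let $\mu=\{\mu_t\}_{t\ge0}$ be a unit-regular integral Brakke flow.
\begin{itemize}
\item[(i)] We call $\mu$ a local solution of problem~\eqref{MCF} if, in a neighborhood of the origin, $\mu_0=M$ and $\mu_t\to M$ as $t\to0^+$.
\item[(ii)] We call $\mu$ a solution of problem~\eqref{MCF} if these conditions hold in $\R^N$ and $\mu$ is a standard Brakke flow with boundary $\Gamma$ in the sense of White~\cite{W21}. In particular, $\mu_t$ has mod $2$ boundary $\Gamma$ for a.a.\ $t$.
\item[(iii)] A forward blow-up of $\mu$ is a limit, for $t>0$, of the images of $\mu$ under dilations $(x,t)\mapsto(\lambda_jx,\lambda_j^2t)$ with $\lambda_j\to\infty$.
\end{itemize}
\end{definition}

An \emph{expander} is an integral varifold $\Sigma$ with $H=x^\perp/2$, so that $t\mapsto\sqrt t\,\Sigma$ is a Brakke flow.
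It is \emph{asymptotic to $\bC$} if, outside a compact set, it is a multiplicity one normal graph over $\bC$ which decays to zero with all derivatives.
It is \emph{minimizing} if it has multiplicity one, is a mod $2$ cycle, and satisfies
\[
\int_{\Sigma\cap B_R}e^{|x|^2/4}\di\calH^n\le\int_{T\cap B_R}e^{|x|^2/4}\di\calH^n
\]
for every $R$ and every rectifiable mod $2$ cycle $T$ that agrees with $\Sigma$ outside $B_R$.

Assumption (A3) is automatic in the two situations of main interest, as we show in Section~2.

\begin{lemma}\label{L1}
Assumptions {\rm(A2)} and {\rm(A3)} hold in each of the following cases:
\begin{itemize}
\item[(i)] $M$ is stationary near the origin, and one tangent cone there is a regular cone of multiplicity one;
\item[(ii)] $M$ is the limit as $t\to0^-$ of a smooth flow $\{M_t\}_{-1\le t<0}$ of closed submanifolds, and one tangent flow at $(0,0)$ is $\sqrt{-t}\,\Sigma_-$, where $\Sigma_-$ is a smooth embedded shrinker of multiplicity one, smoothly asymptotic to a regular cone.
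\end{itemize}
\end{lemma}

Our first theorem applies to all solutions.

\begin{theorem}[Self-similarity]\label{T1}
Suppose {\rm(A2)} and {\rm(A3)}.
Then every forward blow-up of every local solution of problem~\eqref{MCF} has the form $\sqrt t\,\Sigma$, where $\Sigma$ is an expander asymptotic to $\bC$.
\end{theorem}

\begin{corollary}\label{C1}
In case {\rm(ii)} of Lemma~{\rm\ref{L1}}, continue $\{M_t\}$ past $t=0$ as any unit-regular integral Brakke flow.
Then every tangent flow at $(0,0)$ is self-similar for all times.
It equals $\sqrt{-t}\,\Sigma_-$ for $t<0$, $\bC$ for $t=0$, and $\sqrt t\,\Sigma_+$ for $t>0$, where $\Sigma_+$ is an expander.
\end{corollary}

The second theorem provides a distinguished solution.

\begin{theorem}[Resolution by minimizing expanders]\label{T2}
Suppose {\rm(A1)}--{\rm(A3)}.
Then problem~\eqref{MCF} has a solution all of whose forward blow-ups are minimizing expanders.
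\end{theorem}

By Federer~\cite{F70}, the singular set of a minimizing expander has dimension at most $n-2$, and at most $n-7$ if $N=n+1$.
For stationary data we obtain a dichotomy in which no rate is assumed.

\begin{theorem}[Nonuniqueness]\label{T3}
Suppose {\rm(A1)}, that $M$ is stationary in $\R^N\setminus\Gamma$, and that one tangent cone at the origin is a regular cone $\bC$ of multiplicity one.
\begin{itemize}
\item[(i)] If $\bC$ is not area-minimizing mod $2$, then problem~\eqref{MCF} has at least two solutions. One is $\mu_t\equiv M$. For the other, no forward blow-up is static, and there is $c>0$ such that
\[
\mu_t(\R^N)\le\calH^n(M)-ct^{n/2}\quad\text{for small}\ t>0.
\]
\item[(ii)] If $\bC$ is area-minimizing mod $2$, then every forward blow-up of every solution is the static cone $\bC$.
\end{itemize}
\end{theorem}

The last theorem shows that the regularity of the cone cannot be dropped from Theorem~\ref{T1}, even when $x^\perp=0$ near the origin.

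\begin{theorem}[Nonisolated singularities]\label{T4}
Let $M=\partial(\{x_1x_2>0\}\cap B_4)\subset\R^3$, which is a union of two planes near the origin.
Then problem~\eqref{MCF} has a solution none of whose forward blow-ups is self-similar.
\end{theorem}

\begin{remark}
We do not know whether {\rm(A3)} is needed in Theorems~{\rm\ref{T1}} and~{\rm\ref{T2}}.
We do not prove that a given solution has only one forward blow-up.
Theorem~{\rm\ref{T3}(ii)} does not exclude solutions that leave $M$ more slowly than $\sqrt t$.
\end{remark}

We turn to earlier work on self-similarity.
Backward self-similarity of tangent flows comes from Huisken's monotonicity formula \cite{H90,W97}.
Ilmanen~\cite{I95} discussed the forward question and constructed expanders from cones.
The natural forward quantity carries the weight $e^{|x|^2/4t}$, and it is infinite on every expander.
Deruelle--Schulze~\cite{DS20} showed that its difference between two expanding hypersurfaces with the same cone is finite.
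Bernstein--Wang~\cite{BW22} proved that this relative entropy is monotone for hypersurface flows coming out of an exact cone.
For networks and for certain Lagrangian cones, flows modeled on an expander were constructed by gluing in \cite{INS19,BM17}, with monotonicity formulas special to those settings.

The closest result is due to Chodosh, Daniels-Holgate and Schulze~\cite{CDS24}.
For hypersurfaces with $2\le n\le6$, they used barriers to show that the two outermost flows from a conical singularity are modeled on the outermost expanders.
Their statement assumes no rate.
They point out that one would hope the resolution of a conical singularity is always modeled on expanders, but that there are serious obstacles to a forward monotonicity formula when the initial surface is not an exact cone.
Proposition~\ref{Pmono} below is such a formula.
Theorem~\ref{T1} and Corollary~\ref{C1} cover all unit-regular flows, in all dimensions and codimensions.

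We next describe earlier work on nonuniqueness.
For exact minimal hypercones, the link between nontrivial expanders and the failure of area-minimization goes back to Ilmanen~\cite{I95}; see also Ding~\cite{D20}.
Stuvard--Tonegawa~\cite{ST} asked which singularities of a stationary surface force the existence of a nonconstant Brakke flow.
They treated flat singular points of hypersurfaces under a decay assumption and proposed the study of nonplanar tangent cones.
Motegi~\cite{M26} extended their result to a broader class.
Theorem~\ref{T3} addresses this question for regular cones in every codimension, including cones that are stable but not minimizing.

Our method starts from the work of Hisa--Miyamoto~\cite{HM25} on $\partial_tu-\Delta u=f(u)$.
They paste a transformed forward self-similar solution into a singular stationary solution on a region $|x|\le C\sqrt t$.
Comparison with the pasted function keeps the solutions from regularized data uniformly away from the stationary one, so their limit is a second solution.
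The problem needs to be scale invariant only asymptotically.
We follow the same plan.
We paste a profile into the surface at a time $t_j\to0$, run the flow, and show that the gain survives in the limit.
There is no comparison principle in higher codimension, so we measure the gain by the relative entropy.

The main difficulty is the slow convergence to the cone.
At scale $e^{-s}$, the surface is only known to be within a small negative power of $s$ from $\bC$, and comparison with a fixed expander produces errors that are not integrable in $s$.
We therefore compare the flow with itself.
If $M$ varies by $d$ between two scales, we truncate the relative entropy of the two slices at the radius $R$ with $e^{-R^2/4}=d$.
This choice is analogous to the shrinker scale of Colding--Minicozzi~\cite{CM15}.
The truncated entropy is additive, and monotone over short intervals, up to errors $d^{1-\eta}$.
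We sum these errors by repeated bisection, as in the sewing lemma of rough path theory \cite{FP06}.

There are five further sections.
Section~2 treats the two examples in Lemma~\ref{L1}.
Section~3 studies the flow in the exterior region $|x|\ge R_0\sqrt t$.
Section~4 contains the monotonicity formula and the proof of Theorem~\ref{T1}.
In Section~5 we carry out the pasting and prove Theorems~\ref{T2} and~\ref{T3}.
Theorem~\ref{T4} is proved in Section~6.

\section{Examples}
This section proves Lemma~\ref{L1}.
Under (A2), the Cauchy--Schwarz inequality shows that (A3) follows from
\begin{equation}\label{L2cond}
\int_{M\cap B_{r_0}}\frac{|x^\perp|^2}{|x|^{n+2}}\bigl|\log|x|\bigr|^{1+2\beta}\di\calH^n<\infty\quad\text{for some}\ r_0>0.
\end{equation}

\subsection{Example 1: minimal submanifolds}
In case (i), (A2) is Simon's uniqueness theorem for tangent cones \cite{S83}.
The rate follows in the usual way from his \L ojasiewicz inequality.
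It gives $\theta\in(0,1/2)$ such that
\[
|\calH^{n-1}(L')-\calH^{n-1}(L)|^{1-\theta}\le C\|H_{L'}\|_{L^2}
\]
for submanifolds $L'$ of the sphere that are $C^3$-close to $L$, where $H_{L'}$ is the mean curvature in the sphere.
Put $L_r:=r^{-1}(M\cap\partial B_r)$.
The monotonicity formula and the divergence theorem give
\[
e(r):=\int_{M\cap B_r}\frac{|x^\perp|^2}{|x|^{n+2}}=\frac{\calH^n(M\cap B_r)}{r^n}-\frac{\calH^{n-1}(L)}{n}\le\frac{\calH^{n-1}(L_r)-\calH^{n-1}(L)}{n}.
\]
Since $H=0$ and $\nabla^\perp x^\perp=-A(\cdot,x^\top)$, we have $|H_{L_r}|\le C(r^{-1}|x^\perp|+|\nabla^\perp x^\perp|)$.
The field $x^\perp$ solves the Jacobi equation, so interior estimates give $\|H_{L_r}\|_{L^2}^2\le C(e(2r)-e(r/2))$.
Therefore
\[
e(r/2)^{2-2\theta}\le C\bigl(e(2r)-e(r/2)\bigr).
\]
Iteration yields $e(r)\le C|\log r|^{-1/(1-2\theta)}$, and \eqref{L2cond} holds for small $\beta$.

For a concrete case, take a minimal surface in $\R^4$ with a transverse double point.
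By Morgan~\cite{M82}, two transverse planes are area-minimizing mod $2$ only if they are orthogonal.
Hence Theorem~\ref{T3}(i) applies at every other transverse double point.
It applies, for instance, to the part of the complex curve $z_2(z_2-z_1-z_1^2)=0$ in a small closed ball about the origin.

\subsection{Example 2: singular time slices}
In case (ii), put
\[
S:=x^\perp-2tH,\qquad\Theta(t):=\int_{M_t}\frac{e^{-|x|^2/4|t|}}{(4\pi|t|)^{n/2}}.
\]
Huisken's formula reads
\begin{equation}\label{Huisken}
-\Theta'(t)=\int_{M_t}\frac{|S|^2}{4t^2}\,\frac{e^{-|x|^2/4|t|}}{(4\pi|t|)^{n/2}}.
\end{equation}
We use the results of Chodosh--Schulze~\cite{CS21}, extended to all codimensions by Lee--Zhao~\cite{LZ24}.
They show that $|t|^{-1/2}M_t\to\Sigma_-$ locally smoothly, and that for $t$ near $0$ the flow satisfies a \L ojasiewicz inequality
\[
(\Theta(t)-\Theta(0^-))^{2-2\theta}\le C|t\,\Theta'(t)|
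\]
with $\theta\in(0,1/2)$.
Hence $\Theta(t)-\Theta(0^-)\le C|\log|t||^{-1/(1-2\theta)}$, and for small $\beta$,
\begin{equation}\label{Theta}
\int_{-1/2}^0|\Theta'(t)|\,\bigl|\log|t|\bigr|^{1+2\beta}\di t<\infty.
\end{equation}

Apply Proposition~\ref{Ppseudo} below at times $t=-\delta'|x|^2$ with $\delta'$ small.
It shows that the dilated flows converge smoothly on compact subsets of $(\R^N\times(-\infty,0])\setminus\{(0,0)\}$.
This gives (A2), and also $|A|^2\le C/q$ near $(0,0)$, where $q:=|x|^2-t$.

The field $S$ generates parabolic dilations, so it solves the linearized flow equation.
Thus $(\partial_t-\Delta)|S|^2\le2|A|^2|S|^2$.
Let $\phi$ be a cutoff function with small support, equal to $1$ near the origin, and set
\[
\Phi:=\phi(x)\,q^{-n/2-1}|\log q|^{1+2\beta}e^{-Kt/q},\qquad K\ge1.
\]
Then
\[
\frac{d}{dt}\int_{M_t}|S|^2\Phi\le\int_{M_t}|S|^2\left(\partial_t\Phi+C|D^2\Phi|+Cq^{-1/2}|D\Phi|+Cq^{-1}\Phi\right).
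\]
The set where $\phi\ne1$ gives a bounded contribution.
Where $\phi=1$ and $K|t|\le|x|^2$, the bracket is at most $(C-K/2)\Phi/q$, with $C$ independent of $K$.
We fix $K$ so that this is negative.
Where $K|t|>|x|^2$, the bracket is at most $C|t|^{-n/2-2}|\log|t||^{1+2\beta}$.
By \eqref{Huisken} and \eqref{Theta}, the contribution of this region is integrable in time.
Fatou's lemma as $t\to0^-$ gives \eqref{L2cond}, and Lemma~\ref{L1} is proved.

\section{Exterior solutions}
We use two known results.
The first is obtained by Ilmanen's elliptic regularization.

\begin{proposition}[\cite{I94,W21}]\label{Pexist}
Let $T\subset\R^N$ be a bounded $n$-rectifiable set of finite measure whose mod $2$ boundary is a smooth closed submanifold $\Gamma$.
Then there is a standard Brakke flow with boundary $\Gamma$ such that $\mu_0=T$ and $\mu_t\to T$ as $t\to0^+$.
Any sequence of standard flows with boundary $\Gamma$ and locally bounded masses has a subsequence that converges, at each time, to a standard flow with boundary $\Gamma$.
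\end{proposition}

The compactness statement is local, and it applies in particular to blow-ups, with $\Gamma=\emptyset$.
The second result is pseudolocality, combined with local regularity and parabolic estimates up to the initial time.

\begin{proposition}[\cite{B78,W05,INS19}]\label{Ppseudo}
Let $\mu$ be a unit-regular integral Brakke flow in $B(x,r)$ with $\mu_t\to\mu_0$ as $t\to0^+$.
Suppose that $\mu_0$ agrees in $B(x,r)$ with the graph of a smooth map $f$ over an affine $n$-plane, where $|D^kf|\le c_kr^{1-k}$ for $k\ge1$. The graph may miss the ball.
Then $\mu$ is a smooth multiplicity one flow in $B(x,r/2)$ for $0\le t\le\delta r^2$, as long as it is defined, and $|\nabla^kA|\le C_kr^{-1-k}$ there.
The constants $\delta$ and $C_k$ depend only on $N$ and the sequence $(c_k)$.
\end{proposition}

\begin{lemma}\label{Llimit}
Suppose {\rm(A1)}.
Let $\mu^j$ be solutions with boundary $\Gamma$ that start at times $t_j\to0$ from sets $M^j$.
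Suppose that $M^j\to M$ smoothly with multiplicity one near every interior smooth point of $M$, and that $\limsup_j\calH^n(M^j)\le\calH^n(M)$.
Then a subsequence converges, for $t>0$, to a solution of problem~\eqref{MCF}.
\end{lemma}

\begin{proof}
Proposition~\ref{Pexist} gives a standard limit flow $\mu$ with $\mu_t(\R^N)\le\calH^n(M)$.
By Proposition~\ref{Ppseudo}, $\mu_t\to M$ as $t\to0^+$ near each interior smooth point.
These points carry all the measure of $M$, so no mass is left for the rest of $\R^N$.
Hence $\mu_t\to M$.
\end{proof}

From here to the end of Section~5 we assume (A2) and (A3).
Choose $\delta_0\in(0,1)$ so small that $(y,v)\mapsto y+v$ is a diffeomorphism onto its image for $y\in\bC\setminus\{0\}$, $v\perp T_y\bC$ and $|v|<2\delta_0|y|$.
Note that $|y+v|^2=|y|^2+|v|^2$.
Fix a continuous $1$-homogeneous function $\varrho$ with $|x|/2\le\varrho(x)\le|x|$ and $\varrho(y+v)=|y|$ for $|v|\le\delta_0|y|$.
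Put
\[
\Omega_R:=\{x\in\R^N;\ \varrho(x)<R\}.
\]
By (A2), near the origin $M\setminus\{0\}$ is the graph of a normal field $U_0$ on $\bC$ with $|\nabla^kU_0|=o(|y|^{1-k})$ for all $k\ge0$.

\begin{definition}\label{Dext}
An exterior solution is a smooth normal field $U(y,t)$ on
\[
\{(y,t);\ y\in\bC,\ 0<|y|\le r_0,\ 0\le t\le|y|^2/R_0^2\},\qquad R_0\ge1,
\]
whose graphs move by mean curvature, and which satisfies $U(\cdot,0)=U_0$ and
\begin{equation}\label{bounds}
\frac{|U|}{|y|}+|\nabla U|\le\delta_0,\qquad|\nabla^k\partial_t^lU|\le C_{k,l}|y|^{1-k-2l}\quad(k,l\ge0).
\end{equation}
A flow has exterior part $U$ if it coincides with the graph of $U$ where $R_0\sqrt t\le\varrho\le r_0$.
\end{definition}

We apply Proposition~\ref{Ppseudo} in the balls $B(x,c|x|)$ with $c$ small.
It shows that every local solution has an exterior part.
For solutions, the constants $r_0$, $R_0$ and $C_{k,l}$ depend only on $M$.
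Brakke's local mass estimate also gives
\begin{equation}\label{mass}
\mu_t(B_r)\le Cr^n\quad\text{for}\ \sqrt t\le r\le r_0,
\end{equation}
after decreasing $r_0$.
Hence forward blow-ups exist.
In what follows, constants may depend on $M$, $r_0$, $R_0$ and $C_{k,l}$, but not otherwise on the flow.

We measure the variation of $M$ between scales as follows.
For $s\ge s_0:=-\log r_0$ and $\vartheta\in L$, put
\[
\sigma(\vartheta,s):=e^sU_0(e^{-s}\vartheta),\qquad
\omega(s):=s^{-2}+\sup_{s_0\le s'\le s}e^{s'-s}\|\partial_s\sigma(\cdot,s')\|_{L^\infty}.
\]
For an interval $I$ far enough to the right, define
\[
d(I):=\int_I\omega(s)\di s,\qquad R(I):=2\sqrt{\log(1/d(I))}.
\]
Thus $e^{-R(I)^2/4}=d(I)$, and smaller intervals have larger radii.

\begin{lemma}\label{Lomega}
For large $a$, we have $d([a,\infty))\le Ca^{-\beta/2}$.
\end{lemma}

\begin{proof}
At $x=y+U_0(y)$ with $r=|y|$, the vector $y+r\partial_rU_0$ is tangent to $M$.
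Hence $x^\perp=r(\partial_s\sigma)^\perp$.
Since $\partial_s\sigma$ is normal to $\bC$, the quantities $|x^\perp|/|x|$ and $|\partial_s\sigma|$ are comparable.

Let $\ell_k$ and $m_k$ be the $L^1$ and $L^\infty$ norms of $\partial_s\sigma$ on $L\times[k,k+1]$.
By (A3), $\sum_{k\ge a}\ell_k\le Ca^{-\beta}$.
All derivatives of $\sigma$ are bounded, so interpolation gives $m_k\le C_\eta\ell_k^{1-\eta}$ for each $\eta\in(0,1)$.
By H\"older's inequality,
\[
\sum_{a\le k<2a}m_k\le C_\eta a^{\eta-\beta(1-\eta)}.
\]
For small $\eta$ this yields $\sum_{k\ge a}m_k\le Ca^{-\beta/2}$.
The lemma follows, because
\[
d([a,\infty))\le a^{-1}+Ce^{-a/2}+C\sum_{k\ge a/2}m_k.\qedhere
\]
\end{proof}

For an exterior solution $U$, set
\[
U^s(y,t):=e^sU(e^{-s}y,e^{-2s}t),\qquad u(y,s):=U^s(y,1).
\]
The graph of $u(\cdot,s)$ is the slice at time $e^{-2s}$, dilated to unit scale.
The next estimate needs a Gaussian exponent that is almost sharp.

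\begin{lemma}\label{Lgauss}
For every $\eta\in(0,1)$ there are $a_\eta$ and $C_\eta$ with the following property.
Let $U$ and $U'$ be exterior solutions, let $I\subset[a_\eta,\infty)$ be a closed interval of length at least $1$, and let $s,s'\in I$.
Then $w:=u'(\cdot,s')-u(\cdot,s)$ satisfies
\[
|w|+|\nabla w|+|\partial_su(\cdot,s)|\le C_\eta e^{-(1-\eta)|y|^2/4}\quad\text{for}\ R_0\le|y|\le R(I).
\]
\end{lemma}

\begin{proof}
Let $a:=\min I$ and $d:=d(I)$.
Then $d\ge1/(2a^2)$, so $R(I)\le C\sqrt{\log a}$.
Fix $\kappa\in(0,1)$, small compared with $\eta$.

A normal graph moves by mean curvature exactly when
\[
\partial_tU=g^{ij}(y,U,\nabla U)\nabla_i\nabla_jU+b(y,U,\nabla U),
\]
where $g^{ij}$ is the inverse of the induced metric.
The principal part is the same scalar operator on all components.
Consider $W:=(U')^{s'}-U^s$ on
\[
Q:=\{R_\kappa\le|y|\le a^2,\ 0\le t\le1\}.
\]
By \eqref{bounds} and (A2), $|U^s|/|y|+|\nabla U^s|\le C|y|^{-2}+o(1)$ on $Q$ as $a\to\infty$.
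Thus, if $R_\kappa$ and $a$ are large, the eigenvalues of $g^{ij}$ lie in $[1/2,1+\kappa]$.
Subtracting the two equations gives
\[
|\partial_tW-g^{ij}\nabla_i\nabla_jW|\le C(|W|+|\nabla W|).
\]
Put $p:=1+\kappa$ and $m:=(|W|^2+d^2)^{1/2}$.
Then
\[
(\partial_t-g^{ij}\nabla_i\nabla_j)m^p\le pm^{p-2}\left(C|W|^2+C|W||\nabla W|-\frac\kappa2|\nabla W|^2\right)\le C_\kappa m^p.
\]

We check the parabolic boundary of $Q$.
At $t=0$, the definition of $\omega$ gives
\[
|W|\le|y|\int_I\|\partial_s\sigma(\cdot,\xi-\log|y|)\|_{L^\infty}\di\xi\le d|y|^2.
\]
On $|y|=a^2$ we have $|W|\le2|y|\le4d|y|^2$.
On $|y|=R_\kappa$ we have $|W|\le C_\kappa$.

The Hessian of $|y|$ on a cone is nonnegative.
Hence, for every $\lambda>0$,
\[
C'e^{C't}\left(e^{-\lambda(|y|-R_\kappa)+p\lambda^2t}+(d|y|^2)^p\right)
\]
is a supersolution that dominates $m^p$ on the parabolic boundary, with $C'$ depending on $\kappa$ but not on $\lambda$.
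We apply the maximum principle and, at a given point, take $\lambda=(|y|-R_\kappa)/(2p)$.
This gives
\[
|w(y)|\le C_\kappa\exp\left(-\frac{(|y|-R_\kappa)^2}{4p^2}\right)+C_\kappa d|y|^2.
\]
For small $\kappa$ and $|y|\le R(I)+1$, the right side is at most $C_\eta e^{-(1-\eta/2)|y|^2/4}$.
For $|y|\le R_\kappa+1$ the lemma follows directly from \eqref{bounds}.

All derivatives of $u$ and $u'$ in $(y,s)$ are $O(|y|)$.
Interpolation on unit balls therefore gives the bound for $\nabla w$.
Taking $U'=U$ and interpolating in $s'$, on a unit subinterval of $I$ containing $s$, gives the bound for $\partial_su$.
\end{proof}

\section{Relative entropy and self-similar solutions}
Let $\mu$ be an integral Brakke flow near the origin, defined for $t\ge t_*\ge0$, that has an exterior part $U$.
We allow $t_*>0$ for use in Section~5; the exterior solution $U$ is still defined down to $t=0$.
For $e^{-2s}\ge t_*$, the \emph{slice} $\nu_s$ is $\mu_{e^{-2s}}$ dilated by the factor $e^s$.
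Larger $s$ corresponds to earlier time.
Put $V:=H-x^\perp/2$.
In these variables Brakke's inequality reads
\begin{equation}\label{Brakke}
\int\phi\di\nu_a-\int\phi\di\nu_b\le2\int_a^b\!\!\int(D\phi-\phi H)\cdot V\di\nu_s\di s
\end{equation}
for $a<b$ and $0\le\phi\in C^1_c$.
On the exterior part, $V=-\frac12(\partial_su)^\perp$.

The area element of the graph of $u$, weighted by $e^{|x|^2/4}$, is
\[
\calL(y,u,\nabla u)=e^{(|y|^2+|u|^2)/4}J(y,u,\nabla u),
\]
where $J$ is the Jacobian of $y\mapsto y+u(y)$.
Write $\calL_u$ and $\calL_\xi$ for the derivatives in the second and third arguments, and let $\pi[u]$ be the radial component of $\calL_\xi(y,u,\nabla u)$.
The first variation formula gives
\begin{equation}\label{EL}
(\calL_u-\Div\calL_\xi)\cdot w=-\calL\,V\cdot w
\end{equation}
for normal fields $w$ on $\bC$.

Let $\nu$ and $\nu'$ be measures that are the graphs of $u$ and $u'$ near $\partial\Omega_R$.
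We define
\[
\calA_R(\nu):=\int_{\Omega_R}e^{|x|^2/4}\di\nu,\qquad
\calE_R(\nu',\nu):=\calA_R(\nu')-\calA_R(\nu)-\int_{|y|=R}\pi[u]\cdot(u'-u).
\]
The boundary term removes the part of the truncation error that is linear in $u'-u$.

\begin{lemma}\label{Lent}
Let $\eta\in(0,1)$.
After increasing $a_\eta$ and $C_\eta$, the following holds for $I$ as in Lemma~{\rm\ref{Lgauss}} and $2R_0\le R\le R(I)$, with $\e_R:=C_\eta e^{-(1-\eta)R^2/4}$.
Let $\nu,\nu',\nu''$ be slices with parameters in $I$, possibly of different flows.
\begin{itemize}
\item[(i)] $|\calE_{R'}(\nu',\nu)-\calE_R(\nu',\nu)|\le\e_R$ for $R\le R'\le R(I)$;
\item[(ii)] $|\calE_R(\nu'',\nu)-\calE_R(\nu'',\nu')-\calE_R(\nu',\nu)|\le\e_R$;
\item[(iii)] If $I=[a,b]$ and $b-a\le2$, then the slices of a single flow satisfy
\[
\calE_R(\nu_a,\nu_b)+2\int_a^b\!\!\int_{\Omega_R}|V|^2e^{|x|^2/4}\di\nu_s\di s\le\e_R.
\]
\end{itemize}
\end{lemma}

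\begin{proof}
In the range considered, $|u|\le C/|y|+o(1)|y|$ as $a_\eta\to\infty$.
Hence $\calL$ and its first two derivatives in $(u,\xi)$ are bounded by $C_\eta e^{(1+\eta/4)|y|^2/4}$ along the segments joining our graphs.
We apply Lemma~\ref{Lgauss} with $\eta/4$.
It shows that this weight, multiplied by two of the quantities estimated there, has integral at most $\e_R$ over $\{|y|=R\}$.
It remains to see that every error is quadratic.

For (i), put $w:=u'-u$.
By the divergence theorem and \eqref{EL},
\[
\frac{d}{dR}\calE_R(\nu',\nu)=\int_{|y|=R}\Bigl(\calL(y,u',\nabla u')-\calL-\calL_u\cdot w-\calL_\xi\cdot\nabla w-\calL\,V\cdot w\Bigr),
\]
where the terms without arguments are evaluated on $u$.
The integrand is quadratic in $w$, $\nabla w$ and $\partial_su$ by Taylor's formula.
Integration in $R$ gives (i).

The expression in (ii) equals $\int_{|y|=R}(\pi[u']-\pi[u])\cdot(u''-u')$, which is quadratic.

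For (iii), let $\chi$ be a cutoff function supported in $\Omega_R$ and equal to $1$ near $\overline{\Omega_{R_0}}$.
We use \eqref{Brakke} with $\phi=\chi e^{|x|^2/4}$.
We differentiate the integral of $(1-\chi)e^{|x|^2/4}$ over the smooth graph directly.
The terms containing $D\chi$ cancel in the sum, and
\[
\calA_R(\nu_a)-\calA_R(\nu_b)\le-2\int_a^b\!\!\int_{\Omega_R}|V|^2e^{|x|^2/4}\di\nu_s\di s-\int_a^b\!\!\int_{|y|=R}\pi[u(s)]\cdot\partial_su\di s.
\]
So the left side of (iii) is at most
\[
\int_a^b\!\!\int_{|y|=R}\bigl(\pi[u(b)]-\pi[u(s)]\bigr)\cdot\partial_su\di s,
\]
which is again quadratic.
\end{proof}

We can now prove the forward monotonicity formula.
Its error does not depend on the earlier scale $b$.

\begin{proposition}\label{Pmono}
For large $a$, for $b\ge a+1$ with $e^{-2b}\ge t_*$, and for $2R_0\le R\le R([a,\infty))$,
\begin{equation}\label{mono}
\calE_R(\nu_a,\nu_b)+2\int_a^b\!\!\int_{\Omega_R}|V|^2e^{|x|^2/4}\di\nu_s\di s\le C\bigl(a^{-\beta/4}+e^{-R^2/8}\bigr).
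\end{equation}
\end{proposition}

\begin{proof}
Fix $\eta\in(0,1/2)$ with $\eta-(1-\eta)\beta/2\le-\beta/4$.
For $I=[a',b']\subset[a,b]$ of length at least $1$, put
\[
G(I):=\calE_{R(I)}(\nu_{a'},\nu_{b'})+2\int_I\int_{\Omega_R}|V|^2e^{|x|^2/4}\di\nu_s\di s.
\]
Since $R\le R(I)$, Lemma~\ref{Lent}(iii) gives
\begin{equation}\label{leaf}
G(I)\le Cd(I)^{1-\eta}\quad\text{if}\ |I|\le2.
\end{equation}
Suppose that $I$ is split into adjacent intervals $I_1$ and $I_2$ of length at least $1$.
We use (ii) at the radius $R(I)$, and then (i) on each $I_i$ to pass from $R(I)$ to $R(I_i)$.
This gives
\begin{equation}\label{split}
G(I)\le G(I_1)+G(I_2)+Cd(I)^{1-\eta}.
\end{equation}

First let $b'\le4a'$.
Bisect $I$ repeatedly until the pieces have length between $1$ and $2$.
The function $d$ is additive.
By H\"older's inequality, the sum of $d^{1-\eta}$ over the $2^j$ intervals of generation $j$ is at most $2^{j\eta}d(I)^{1-\eta}$.
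Hence \eqref{leaf}, \eqref{split} and Lemma~\ref{Lomega} give
\[
G(I)\le C\sum_{2^j\le4a'}2^{j\eta}d(I)^{1-\eta}\le C(a')^{-\beta/4}.
\]
If $b'>4a'$, we split at $2a'$ and obtain $G([a',b'])\le G([2a',b'])+C(a')^{-\beta/4}$.
Iterating from $a'=a$ and summing the geometric series, we find $G([a,b])\le Ca^{-\beta/4}$.
Finally, (i) changes the radius from $R([a,b])$ to $R$ at a cost $Ce^{-R^2/8}$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{T1}}]
Fix $R\ge2R_0$ and a large $a$.
By \eqref{mass} and \eqref{bounds}, $\calE_R(\nu_a,\nu_b)$ is bounded below independently of $b$.
Proposition~\ref{Pmono} gives
\[
\int_a^\infty\!\!\int_{\Omega_R}|V|^2\di\nu_s\di s<\infty.
\]
Let $\hat\nu_s=\lim_j\nu_{s+s_j}$, $s\in\R$, be the slices of a forward blow-up.
By lower semicontinuity, $V=0$ on $\hat\nu_s$ for a.a.\ $s$.
The exterior parts converge smoothly.
Their limit is independent of $s$ because $V=0$.
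It satisfies $|\nabla^ku|\le C_k|y|^{-1-k}$ by \eqref{bounds}, because its initial value is zero.
Thus almost every $\hat\nu_s$ is an expander asymptotic to $\bC$, and these expanders agree outside $\Omega_{2R_0}$.

It remains to exclude a loss of mass.
Take two such parameters $s<s'$.
By \eqref{Brakke}, $\hat\nu_s\le\hat\nu_{s'}$.
Both varifolds satisfy
\[
\int\Bigl(\Div X+\frac{x\cdot X}2\Bigr)e^{|x|^2/4}=0
\]
for compactly supported vector fields $X$.
We choose $X=x$ near $\overline{\Omega_{2R_0}}$ and subtract.
Then
\[
\int\Bigl(n+\frac{|x|^2}2\Bigr)e^{|x|^2/4}\di(\hat\nu_{s'}-\hat\nu_s)=0,
\]
so $\hat\nu_s=\hat\nu_{s'}$.
Since $\hat\nu_s$ is monotone in $s$, it is the same expander for all $s$.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{C1}}]
As in Example~2, Proposition~\ref{Ppseudo} shows that the continued flow is smooth across $t=0$ in a punctured neighborhood of the origin.
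The area ratios are bounded, so no mass concentrates at the origin.
Hence the flow is a local solution for $t\ge0$, and Lemma~\ref{L1} and Theorem~\ref{T1} apply.
\end{proof}

\section{Nonuniqueness (isolated singularities)}
In this section we also assume (A1).
The set of solutions of problem~\eqref{MCF} is nonempty by Proposition~\ref{Pexist} and sequentially compact by Lemma~\ref{Llimit}.
We identify a forward blow-up with its expander.
Parts (i) and (ii) of Lemma~\ref{Lent}, with $I=[a,\infty)$, remain true when any of the slices is replaced by a forward blow-up.
Hence, for forward blow-ups $\Sigma$ and $\Sigma'$ of any two solutions, the limit
\[
\calE(\Sigma',\Sigma):=\lim_{R\to\infty}\calE_R(\Sigma',\Sigma)
\]
exists, with error at most $Ce^{-R^2/8}$.
It satisfies $\calE(\Sigma'',\Sigma)=\calE(\Sigma'',\Sigma')+\calE(\Sigma',\Sigma)$.
Fix one forward blow-up $\Sigma_*$ of one solution.

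\begin{lemma}\label{Lmin}
For a solution $\mu$, the number $E(\mu):=\calE(\Sigma,\Sigma_*)$ is the same for all forward blow-ups $\Sigma$ of $\mu$.
The function $E$ attains its minimum on the set of solutions.
\end{lemma}

\begin{proof}
Let $\Sigma$ and $\Sigma'$ be forward blow-ups of $\mu$.
In \eqref{mono}, let $b\to\infty$ along a sequence with $\nu_b\to\Sigma$.
Then
\begin{equation}\label{toSigma}
\calE_R(\nu_a,\Sigma)\le C\bigl(a^{-\beta/4}+e^{-R^2/8}\bigr).
\end{equation}
Next let $\nu_a\to\Sigma'$, and then $R\to\infty$.
We get $\calE(\Sigma',\Sigma)\le0$.
By symmetry and additivity, $\calE(\Sigma',\Sigma)=0$, so $E(\mu)$ is well defined.

By \eqref{toSigma} and Lemma~\ref{Lent},
\[
\calE_R(\nu_a,\Sigma_*)\le E(\mu)+C\bigl(a^{-\beta/4}+e^{-R^2/8}\bigr),
\]
where $C$ is the same for all solutions.
Apply this to a convergent sequence $\mu^i\to\mu$.
We let $i\to\infty$, then $a\to\infty$ along a blow-up sequence of $\mu$, and then $R\to\infty$.
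This gives $E(\mu)\le\liminf_iE(\mu^i)$.
The minimum exists by compactness.
\end{proof}

The next lemma is the pasting step.
It says that a gain made at an arbitrarily small scale is retained by a solution starting from $M$ itself.

\begin{lemma}\label{Lpaste}
Let $\Sigma$ be a forward blow-up of a solution $\mu$.
Let $T$ be a rectifiable mod $2$ cycle of locally finite measure that agrees with $\Sigma$ outside a compact subset of $\Omega_{R_1}$, where $R_1\ge2R_0$.
Then there is a solution $\mu'$ with
\[
E(\mu')\le E(\mu)+\calA_{R_1}(T)-\calA_{R_1}(\Sigma).
\]
\end{lemma}

\begin{proof}
Let $u_\Sigma$ be the exterior graph of $\Sigma$.
Choose $b_j\to\infty$ with $u(\cdot,b_j)\to u_\Sigma$ locally smoothly.
After a small change of $b_j$, the measure $\mu_{t_j}$ at $t_j:=e^{-2b_j}$ is an integral varifold with mod $2$ boundary $\Gamma$.
Let $\chi(|y|)$ be a cutoff function equal to $1$ near $R_1$ and to $0$ near $R_1+1$.
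Define
\[
T_j:=\begin{cases}
T & \text{in}\ \Omega_{R_1},\\
\text{the graph of}\ \chi u_\Sigma+(1-\chi)u(\cdot,b_j) & \text{in}\ \Omega_{R_1+1}\setminus\Omega_{R_1},\\
\text{the mod $2$ chain of}\ \nu_{b_j} & \text{outside}\ \Omega_{R_1+1}.
\end{cases}
\]
The set $M^j:=\sqrt{t_j}\,T_j$ has mod $2$ boundary $\Gamma$, and $\calH^n(M^j)\le\calH^n(M)+Ct_j^{n/2}$.
Let $\mu^j$ be the flow of Proposition~\ref{Pexist} that starts from $M^j$ at time $t_j$.
By Proposition~\ref{Ppseudo} and Lemma~\ref{Llimit}, a subsequence converges to a solution $\mu'$ of problem~\eqref{MCF}.

Apply Proposition~\ref{Ppseudo} at time $t_j$, in the balls $B(x,c|x|)$ that avoid the modified region.
It shows that $\mu^j$ is a smooth graph over $\bC$ in $\{R_2\sqrt t\le\varrho\le r_0/2\}$, with bounds of the form \eqref{bounds}.
The radius $R_2>R_1+1$ and the bounds do not depend on $j$.
We extend this graph to $0\le t\le t_j$ by the exterior part of $\mu$.
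The two pieces agree at $t_j$ and solve the same equation, so they form an exterior solution.
Therefore Proposition~\ref{Pmono} applies to $\mu^j$ with $b=b_j$ and with a constant independent of $j$:
\[
\calE_R(\nu^j_a,T_j)\le C\bigl(a^{-\beta/4}+e^{-R^2/8}\bigr)\quad\text{for}\ 2R_2\le R\le R([a,\infty)).
\]
As $j\to\infty$, $T_j\to T$ as measures, and smoothly outside $\Omega_{R_1}$.
Since $T$ and $\Sigma$ have the same exterior graph, we obtain
\[
\calE_R(\nu'_a,\Sigma)+\calA_{R_1}(\Sigma)-\calA_{R_1}(T)=\calE_R(\nu'_a,T)\le C\bigl(a^{-\beta/4}+e^{-R^2/8}\bigr).
\]
We let $a\to\infty$ along a blow-up sequence of $\mu'$, and then $R\to\infty$.
The first term tends to $E(\mu')-E(\mu)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{T2}}]
Let $\mu$ minimize $E$, and let $\Sigma$ be any forward blow-up of $\mu$.
By Lemma~\ref{Lpaste}, $\calA_{R_1}(\Sigma)\le\calA_{R_1}(T)$ for every large $R_1$ and every $T$ as in that lemma.
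The mod $2$ chain of $\Sigma$ is a cycle by Proposition~\ref{Pexist}.
Taking this chain as $T$ shows that $\Sigma$ has multiplicity one.
Hence $\Sigma$ is minimizing.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{T3}}]
Assumptions (A2) and (A3) hold by Lemma~\ref{L1}.
The constant flow is a solution; it is unit-regular by Allard's theorem.
Note also that an expander with $H=0$ is stationary and has $x^\perp=0$, so it is a cone.
If it is asymptotic to $\bC$, then it equals $\bC$.

For (i), let $\mu$ be the solution of Theorem~\ref{T2}.
The cone $\bC$ is not a minimizing expander.
Indeed, a competitor with smaller area can be scaled into a small ball, where the weight is arbitrarily close to $1$.
So no forward blow-up of $\mu$ has $H\equiv0$.
By compactness and lower semicontinuity,
\[
\liminf_{t\to0^+}\ t^{-n/2}\int_0^t\!\!\int|H|^2\di\mu_{t'}\di t'>0.
\]
By Brakke's inequality, the double integral is at most $\calH^n(M)-\mu_t(\R^N)$.
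This proves (i).

For (ii), let $\Sigma$ be a forward blow-up of a solution.
The field $U\equiv U_0$ is an exterior solution, with blow-up $\bC$.
By Lemma~\ref{Lgauss}, $|u_\Sigma|+|\nabla u_\Sigma|\le Ce^{-|y|^2/8}$.
We apply the divergence theorem to the vector field $x$ on $\Sigma\cap\Omega_R$ and on $\bC\cap\Omega_R$.
The boundary terms differ by $o(1)$ as $R\to\infty$, and $H\cdot x=2|H|^2$ on $\Sigma$.
Hence
\[
n\bigl(\Sigma(\Omega_R)-\bC(\Omega_R)\bigr)=-2\int_{\Omega_R}|H|^2\di\Sigma+o(1).
\]
On the other hand, the mod $2$ chain of $\Sigma\cap\Omega_R$, together with the band
\[
\{y+\tau u_\Sigma(y);\ |y|=R,\ 0\le\tau\le1\},
\]
has the same boundary as $\bC\cap\Omega_R$.
The band has area $o(1)$ and $\bC$ is minimizing, so $\Sigma(\Omega_R)\ge\bC(\Omega_R)-o(1)$.
Thus $H=0$, and $\Sigma=\bC$.
\end{proof}

\section{Nonuniqueness (nonisolated singularities)}
Two crossing lines can be resolved by expanding curves in two ways.
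We paste these two resolutions alternately along the line where the planes meet.

Let $\gamma$ be the convex expanding curve in the open first quadrant of $\R^2$ that is asymptotic to the two half-axes (see \cite{B78,INS19}).
It approaches them exponentially fast, with all derivatives.
Let $Z_0$ be the union of the closed convex region bounded by $\gamma$ and its reflection in the origin.
Let $Z_k$, $k\in\mathbb Z$, be the rotation of $Z_0$ by the angle $k\pi/2$.
Then $Z_{k+2}=Z_k$ and $Z_0\cap Z_1=\emptyset$.

Fix $\delta\in(0,1)$ such that the two components of $Z_0$ are more than $5\delta$ apart.
Let $f$ be smooth and nondecreasing on $[0,\infty)$, with $f(r)=r^2$ for $r\le\delta$ and $f(r)=1$ for $r\ge2\delta$.
For $x=(x',x_3)\in\R^3$, put
\[
\Phi_k(x,t):=f\bigl(\dist(x'/\sqrt t,Z_k)\bigr),\qquad
\zeta_k(x):=2^{-k}\bigl(4^{k-1}-|x-p_k|^2\bigr),
\]
where $p_k:=(0,0,3\cdot2^{k-1})$.
The balls $\{\zeta_k>0\}$ are disjoint, and they lie in $B_2$ for $k\le0$.

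\begin{lemma}\label{LPhi}
Wherever $\Phi_k>0$, every $2$-plane $P$ satisfies
\[
\partial_t\Phi_k-\tr_PD^2\Phi_k\le C\Phi_k/t.
\]
\end{lemma}

\begin{proof}
Let $h:=\dist(x',\sqrt tZ_k)$.
We may assume $h\le2\delta\sqrt t$, since $\Phi_k=1$ elsewhere.
Let $\kappa\in[0,C/\sqrt t]$ be the curvature of $\partial(\sqrt tZ_k)$ at the nearest point.
Then $\partial_th=\kappa$ and $D^2h=\lambda\,e\otimes e$, where $\lambda=\kappa/(1+h\kappa)$ and $e\perp Dh$ is a unit vector.
Writing $D^Ph$ for the projection of $Dh$ to $P$, we have $\tr_PD^2h\ge\lambda(1-|D^Ph|^2)$.
Thus
\[
(\partial_t-\tr_PD^2)h^2\le2h(\kappa-\lambda)+2(h\lambda-1)|D^Ph|^2\le2\kappa^2h^2.
\]
This proves the claim for $h<\delta\sqrt t$, where $\Phi_k=h^2/t$.
For $\delta\sqrt t\le h\le2\delta\sqrt t$, we have $\Phi_k\ge\delta^2$ and $|\partial_t\Phi_k|+|D^2\Phi_k|\le C/t$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{T4}}]
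Fix a large $\Lambda$, and let $\e>0$ be small.
For each $k\le0$ with $2^k\ge\Lambda\e$, we replace $M$ inside the ball $\{\zeta_k>0\}$ by $\partial(\e Z_k)\times\R$.
Away from an $O(\e)$-neighborhood of the $x_3$-axis, this surface is an exponentially decaying graph over $M$.
We cut off the graph function in the shell $0<\zeta_k<\e$.
Near the two poles of the ball, we close the surface by pieces of diameter $O(\e)$ and area $O(\e^2)$.
The result is a mod $2$ cycle $M^\e$ with the following properties:
\begin{itemize}
\item $M^\e=\partial(\e Z_k)\times\R$ in $\{\zeta_k>\Lambda\e\}$ for every $k\le0$;
\item $M^\e\to M$ smoothly near every smooth point of $M$, and $\calH^2(M^\e)\to\calH^2(M)$.
\end{itemize}
Let $\mu^\e$ be the flow of Proposition~\ref{Pexist} that starts from $M^\e$ at time $\e^2$.

We claim that there are $m$ and $K$, independent of $\e$ and $k\le0$, such that
\begin{equation}\label{trap}
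\Phi_k\le\Psi_k:=\bigl(Kt/\zeta_k^2\bigr)^m
\end{equation}
on the space-time support of $\mu^\e$ in $\{\zeta_k>0\}$.
Take $K>\Lambda^2$.
The inequality is strict at $t=\e^2$ and near $\{\zeta_k=0\}$.
If it fails, there is a first time and a point of the support at which $\Phi_k=\Psi_k\in(0,1]$.
By the maximum principle for Brakke flows \cite{AS96}, there is a $2$-plane $P$ such that
\[
(\partial_t-\tr_PD^2)(\Phi_k-\Psi_k)\ge0
\]
at that point.
There we have $\partial_t\Psi_k=m\Psi_k/t$ and $|D^2\Psi_k|\le Cm^2\Psi_k/\zeta_k^2\le Cm^2\Psi_k/(Kt)$.
Lemma~\ref{LPhi} gives $0\le C-m+Cm^2/K$.
This is false if we choose first $m$ and then $K$ large, and the claim follows.

By Lemma~\ref{Llimit}, a subsequence of $\mu^\e$ converges to a solution $\mu$ of problem~\eqref{MCF}, and $\mu$ satisfies \eqref{trap}.
The dilation $(x,t)\mapsto(4x,16t)$ turns the inequality for $k$ into the one for $k+2$.
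Every forward blow-up is a dilate of a limit taken along powers of $4$, and such a limit satisfies \eqref{trap} for all $k\in\mathbb Z$.

Suppose that such a limit is self-similar, say $\sqrt t\,\Sigma$.
By Proposition~\ref{Ppseudo} there is $\ell>0$ such that, for every $z\in\R$, the support of $\Sigma$ contains a point $y$ within distance $1$ of $(\ell,0,z)$.
Let $z$ be large.
For $k=0$ and $k=1$, choose $t$ so that $\sqrt t\,y_3=3\cdot2^{k-1}$, and apply \eqref{trap} at $(\sqrt t\,y,t)$.
We obtain
\[
f(\dist(y',Z_0))+f(\dist(y',Z_1))\le Cz^{-2m}.
\]
The points $y'$ stay bounded as $z\to\infty$, so they accumulate at a point of $Z_0\cap Z_1$.
This set is empty.
Hence no forward blow-up of $\mu$ is self-similar.
\end{proof}

\end{document}
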